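# Kirillov–Reshetikhin crystals, randomized box-ball systems and limit shapes in all affine types

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuniba, Lyu and Okado showed in type $A^{(1)}_n$ that the stationary local energy of a randomized box-ball system solves the difference equation which the thermodynamic Bethe ansatz predicts for the limit shape of rigged configurations. They conjectured the same in types $D$ and $E$, assuming that Kirillov–Reshetikhin (KR) crystals exist. We prove the statement in every affine type, twisted or not. We remove the assumption by showing that every KR module has a crystal pseudobase. We also prove that the carrier process is irreducible and that the solution is the true limit shape, with a large deviation principle for all real chemical potentials.

## 1. Background and main results

### 1.1. Box-ball systems

A state of a generalized box-ball system (BBS) is a word of length $L$ in a KR crystal $B^{(r)}_s$. It evolves when a carrier from another KR crystal $B^{(a)}_i$ passes through it. The carrier collects a local energy $H$ at each site, and the total $E^{(a)}_i$ is conserved.

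In type $A^{(1)}_n$ a highest state corresponds to a rigged configuration with Young diagrams $\mu_1,\dots,\mu_n$. The energy $E^{(a)}_i$ is then the number $e^{(a)}_i$ of boxes in the first $i$ columns of $\mu_a$ [Sa].

### 1.2. The limit shape problem

When the state is random, $\lim e^{(a)}_i/L$ has two natural candidates. One is the stationary mean $h^{(a)}_i$ of the local energy. The other solves a difference equation derived from the Fermionic formula by the thermodynamic Bethe ansatz (TBA). The main theorem of [KLO] identifies them in type $A^{(1)}_n$ for positive chemical potentials.

That paper conjectures the same for $D^{(1)}_n$ and $E^{(1)}_{6,7,8}$, and proposes the remaining types as a further problem. It also conjectures that the carrier process is irreducible. Its passage to the limit shape is heuristic. Kuniba and Lyu [KL] later proved irreducibility, convergence and large deviations for type $A^{(1)}_n$ with $(r,s)=(1,1)$. For other developments in type $A$ see [LLPS, KMP].

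The existence of KR crystals was conjectured in [HKOTY, HKOTT]. Crystal pseudobases (crystal bases up to signs) were constructed for many families in [KMN, Ka, OS, Nao, BS, NS]. These leave two nodes of $E^{(1)}_7$, five of $E^{(1)}_8$, and one each of $F^{(1)}_4$ and $E^{(2)}_6$. The recent paper [JS] lists a uniform proof as open.

### 1.3. Main results

We prove the following for every affine type and all $(a,i)$, $(r,s)$.

1. The KR crystals exist and are simple (Theorem 2.2).
2. The carrier process is irreducible, and $E^{(a)}_i/L$ concentrates exponentially at $h^{(a)}_i$ (Proposition 3.1, Theorem 3.2).
3. The array $h^{(a)}_i/d_a$ is the unique bounded solution of the TBA difference equation and has the predicted boundary value, also when some chemical potentials vanish (Theorem 5.1). Here $d_a\in\{1,2,3\}$, and $d_a=1$ in untwisted types.
4. The Young diagrams satisfy a large deviation principle with an explicit rate function, and this solution is their limit shape (Theorem 5.2).

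The proof in [KLO] uses the $X=M$ theorem, which is not available in all types. We instead read the mean energy from determinants of $R$ matrices, which are multiplicative along the $T$-system.

### 1.4. Outline of the paper

Section 2 constructs the crystals. Section 3 treats the randomized BBS, and Section 4 introduces the Fermionic measure. Section 5 proves the two main theorems. Sections 6 and 7 contain examples and remarks.

## 2. KR modules and crystals

### 2.1. Notation and known results

Let $\hat{\mathfrak g}$ be an affine Lie algebra with nodes $0,\dots,n$, and let $\mathfrak g$ be the simple Lie algebra on $1,\dots,n$. The node $0$ is the usual one, except in type $A^{(2)}_{2n}$, where $\alpha_0$ is the longest simple root. Let $\varpi_a$ be the fundamental weights of $\mathfrak g$, with $\varpi_n$ doubled in type $A^{(2)}_{2n}$. Define $C$ by $\alpha_b=\sum_aC_{ab}\varpi_a$.

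In untwisted types put $t_a=|\text{long root}|^2/|\alpha_a|^2$ and $d_a=1$. In twisted types put $t_a=1$. There $d_a$ is the order of the twist if $\alpha_a$ is long and the type is not $A^{(2)}_{2n}$, and $d_a=1$ otherwise. The matrix $G_{ab}=d_aC_{ab}/t_a$ is symmetric and positive definite, and $C^{-1}$ has nonnegative entries.

An array $f=(f^{(a)}_i)_{1\le a\le n,\ i\ge1}$ is extended by $f^{(a)}_0=0$ and by linear interpolation to functions $f^{(a)}(u)$. Put
$$(\Delta f)^{(a)}_i=2f^{(a)}_i-f^{(a)}_{i-1}-f^{(a)}_{i+1},\qquad (\mathsf Cf)^{(a)}_i=\sum_bC_{ab}f^{(b)}(it_b/t_a).$$

Let $\mathbb K$ be the algebraic closure of $\mathbb C(q)$ in the field of Puiseux series, with $\operatorname{val}q=1$. Its subfield $\mathbb K_{\mathbb R}$ of real series is real closed, with $q$ a positive infinitesimal. Let $\Gamma$ be the group of elements $\zeta q^e$ with $\zeta$ a root of unity and $e\in\mathbb Q$.

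For $U=U'_q(\hat{\mathfrak g})$ and its crystals we follow the conventions of [Ka]. The twist $M_c$ of a module $M$ multiplies $e_0$ by $c$ and $f_0$ by $c^{-1}$. A *top vector* spans a one-dimensional highest weight space. A module is *cocyclic* if every nonzero submodule contains its top vector.

Let $V_a$ be the fundamental module, and let $\theta=\theta_a=q^{1/t_a}$. The KR module $W^{(a)}_i$ is the simple submodule generated by the top vector of
$$(V_a)_{\theta^{1-i}}\otimes(V_a)_{\theta^{3-i}}\otimes\cdots\otimes(V_a)_{\theta^{i-1}}.$$
Its character is $Q^{(a)}_i$. We use the following known facts.

**(F1) $R$ matrices** ([AK, Ka]; see also [KKOP]). The universal $R$ matrix $M\otimes N_z\to N_z\otimes M$ is a power series in $z$ with invertible constant term. It is functorial and multiplicative in tensor products. It multiplies a product of top vectors by a scalar $a_{M,N}(z)$, which depends bimultiplicatively on the two highest monomials. For tensor products of simple modules, division by this scalar gives a rational function $R_{M,N}(z)$, and $R_{N,M}(1/z)R_{M,N}(z)=1$.

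**(F2) Fundamental modules** [Ka, N2, BN]. The module $V_a$ is bar invariant and has a polarization, that is, a positive definite invariant symmetric form. We have $(V_a)_\zeta\simeq V_a$ if $\zeta^{d_a}=1$. The poles of $R_{V_a,V_b}$ lie in $\Gamma$. The top vector generates $(V_a)_x\otimes(V_b)_y$ if $\operatorname{val}x\ge\operatorname{val}y$.

**(F3) Invariant forms** ([KMN]; see [OS, NS]). Invariant pairings multiply under tensor products, and an invariant form on $M$ pairs $M_c$ with $M_{1/c}$. Each KR module has a nondegenerate invariant symmetric form with $(v,v)=1$ on its top vector $v$. Let $q_s$ be the root of $q$ used to define $U$, and put
$$\mathcal Z=\{f/g: f\in\mathbb Z[q_s^{\pm1}],\ g\in\mathbb Z[q_s],\ g(0)=1\}.$$
The form is $\mathcal Z$-valued on $U_{\mathcal Z}v$, where $U_{\mathcal Z}$ is the $\mathcal Z$-subalgebra generated by the Chevalley generators.

**(F4) $q$-characters** [FM, N1, H1, H2]. Index the variables so that $(V_a)_c$ has highest monomial $Z_{a,c}$. For a suitable choice of Drinfeld generators the following hold.

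- Every non-highest monomial of $W^{(a)}_i$ is the highest one times $A^{-1}_{a,\theta^i}$ times a product of further factors $A^{-1}_{b,c}$.
- In the root monomial $A_{b,c}$, the only variable whose index has maximal valuation is $Z_{b,c\theta_b}$. Its exponent is $1$.
- The weight $i\varpi_a-\alpha_b$ has multiplicity $\delta_{ab}$ in $W^{(a)}_i$.
- The coproduct of a Cartan current $\phi$ is $\phi\otimes\phi$ plus terms that raise the weight of one fixed tensor factor and lower that of the other [Da, JM].

**(F5) $T$-system** [N1, H1, H2]. In the Grothendieck ring,
$$[(W^{(a)}_i)_\theta\otimes(W^{(a)}_i)_{1/\theta}]=[W^{(a)}_{i+1}\otimes W^{(a)}_{i-1}]+[S^{(a)}_i].\tag{2.1}$$
The highest monomial of $S^{(a)}_i$ is that of the left side times $\prod_{k=1}^iA^{-1}_{a,\theta^{i+1-2k}}$. The module $S^{(a)}_i$ is a tensor product of modules $(W^{(b)}_j)_c$ with $|\operatorname{val}c|<1/t_b$. Their labels are specified by the following identity, valid for every array $f$:
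$$\sum_{\text{factors }(b,j)}d_bf^{(b)}_j=d_a(2f-\mathsf Cf)^{(a)}_i.\tag{2.2}$$

**(F6) Growth.** The dimension of $W^{(a)}_i$ is polynomially bounded in $i$. In untwisted types its classical limit is generated over $\mathfrak n^-[t]$ by a vector killed by $t^k\mathfrak n^-[t]$, with $k$ independent of $i$ [C1], so the PBW theorem gives the bound. Twisted KR modules have the dimensions of untwisted ones [H2].

### 2.2. Poles of the $R$ matrix

In untwisted types, the bound in (i) below goes back to Chari [C2].

**Lemma 2.1.** *Let $V=W^{(a)}_i$, $W=W^{(r)}_s$ and $\kappa=|i/t_a-s/t_r|+1/t_a+1/t_r$.*

*(i) The poles of $R_{V,W}$ lie in $\Gamma$ and have valuation at least $\kappa$. For every root of unity $\zeta$, the module $V\otimes W_\zeta$ is cocyclic.*

*(ii) For fixed $W$, the degree of the denominator of $R_{V,W}$ is bounded in $i$.*

*Proof.* The map $R_{V,W}$ is a restriction of a product of fundamental $R$ matrices, so its poles lie in $\Gamma$. We prove (i) for both orders of $V$ and $W$, so we may assume $i/t_a\ge s/t_r$.

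Call a monomial *right-negative* if its variables of maximal valuation have negative exponents. This property is preserved by products. Let $c\in\Gamma$ satisfy $\operatorname{val}c>-\kappa$. By (F4), a non-highest monomial of $V_c$ is right-negative, and its maximal valuation is at least
$$\operatorname{val}c+(i+1)/t_a>(s-1)/t_r.$$
Hence its product with any monomial of $W$ is right-negative, and in particular is not dominant.

Order the two factors so that $W$ tensored with the top vector $v$ of $V_c$ is stable under the Cartan currents. The quotient by this subspace has no dominant monomial. So every highest $\ell$-weight vector is the product of $v$ with some $w'\in W$. The vector $w'$ is an eigenvector of the Cartan currents and is killed by $e_1,\dots,e_n$. By the Drinfeld relations it is killed by all raising currents, so it is the top vector of $W$. The tensor product is therefore cocyclic.

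The order in question must be $W\otimes V_c$. Indeed $(V_a)_\theta\otimes(V_a)_{1/\theta}$ is reducible and generated by its top vector, so it is not cocyclic.

The bar involution reverses tensor products, fixes KR modules, and sends $\zeta q^e$ to $\zeta q^{-e}$. Thus $V_c\otimes W$ is cocyclic for $c\in\Gamma$ with $\operatorname{val}c<\kappa$. The leading coefficient of an $R$ matrix at a pole is a nonzero homomorphism whose image misses the top vector. Its target cannot be cocyclic, which proves (i).

For (ii), embedding $W$ in a product of $s$ fundamental modules reduces us to $s=1$. Then $R_{V,W}(z)$ is a restriction of the product of the maps $R_{V_a,V_r}(z\theta^{2k-i-1})$, $1\le k\le i$. Only boundedly many of these have a pole of valuation at least $\kappa\ge i/t_a$. ∎

A cocyclic module with a nondegenerate invariant form is simple. Indeed, the orthogonal complement of a nonzero submodule misses the top vector, so it is zero. Hence $V\otimes W$ is simple.

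### 2.3. Existence of KR crystals

A *crystal pseudobase* is defined like a crystal base, with the basis $B$ replaced by $B\sqcup(-B)$. Passing to the quotient by signs gives a crystal. A crystal of $W^{(a)}_i$ is *simple* if the weight of every extremal element is Weyl conjugate to $i\varpi_a$ [AK].

**Theorem 2.2.** *In every affine type, $W^{(a)}_i$ has a crystal pseudobase, and its crystal $B^{(a)}_i$ is simple.*

Step 1 below adapts the complementary series argument known for Speh representations (cf. [Ta]). Step 3 uses translations of extremal vectors, as in [AK]. The integrality argument of Step 4 is due to [KMN].

*Proof.* **Step 1: the form is positive definite.** Write $W_i=W^{(a)}_i$ and work over $\mathbb K_{\mathbb R}$. We argue by induction on $i$, starting from (F2). Put $R=R_{W_i,W_i}$. For $\theta\le x\le1$, give $M(x)=(W_i)_x\otimes(W_i)_{1/x}$ the invariant form
$$\langle u,u'\rangle_x=(u,R(x^{-2})u').$$
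By Lemma 2.1 it has no pole on this interval. It is symmetric for generic $x$, since $M(x)$ is then simple, and hence for all $x$. It is nondegenerate for $x>\theta$, because every positive pole of $R$ is at most $\theta^2$, so that the inverse $R(x^2)$ exists.

Since $M(1)$ is simple, $R(1)=1$, and the form at $x=1$ is positive definite by induction. By continuity, which is valid over a real closed field, it is positive definite for $x>\theta$ and positive semidefinite at $x=\theta$.

The quotient of $M(\theta)$ by the radical is positive definite, hence semisimple, and the top vector survives in it. By (2.1) it contains the simple module $W_{i+1}\otimes W_{i-1}$. By uniqueness of the normalized invariant form, the product form on this module is positive definite. Restricting to $W_{i+1}$ tensored with the top vector completes the induction.

**Step 2: reduction at $q=0$.** Let $V=W_i$, with top vector $v$ of weight $\lambda_0=i\varpi_a$. Put $\mathcal L=\{u:\operatorname{val}(u,u)\ge0\}$, and let $\bar V$ be its reduction modulo the maximal ideal. This is a Euclidean space of dimension $\dim V$.

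Fix $j\in\{0,\dots,n\}$. Then $V$ is an orthogonal sum of simple modules for the $j$-th copy of $U_q(\mathfrak{sl}_2)$. If $e_ju=0$ and $(u,u)=1$, each nonzero $f_j^{(k)}u$ has norm $1$ at $q=0$. So $\bar V$ has an orthonormal basis of weight vectors arranged in $j$-strings. This basis may depend on $j$. It follows that the Kashiwara operators $\tilde e_j,\tilde f_j$ act on $\bar V$ as mutually adjoint contractions, and that the tensor product rule holds for products of these basis vectors.

Let $z$ be a root of unity. The modules $V\otimes V_z$ and $V_z\otimes V$ are cocyclic and carry positive definite invariant Hermitian forms. So they are simple, and $R(z)$ is unitary.

By Lemma 2.1, the monic denominator of $R(z)$ reduces to a power of $z$. In an orthonormal basis, the numerator has entries of nonnegative valuation at all roots of unity. By interpolation the same is true of its coefficients. Thus $R(z)$ reduces to a Laurent polynomial
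$$\bar R(z):\bar V\otimes\bar V[z^{\pm1}]\longrightarrow\bar V[z^{\pm1}]\otimes\bar V,\qquad\bar R(1)=1,$$
which commutes with all Kashiwara operators. On the factor $\bar V[z^{\pm1}]$, the operator $\tilde e_0$ also multiplies by $z$.

**Step 3: extremal vectors.** Let the reflection $s_j$ act on a vector of weight $\mu$ by $\tilde f_j^{\langle h_j,\mu\rangle}$ or $\tilde e_j^{-\langle h_j,\mu\rangle}$, according to the sign of $\langle h_j,\mu\rangle$. Call a weight vector of $\bar V$ *extremal* if, for every $j$, each of its iterated reflections is killed by $\tilde e_j$ or by $\tilde f_j$.

We claim that a nonzero extremal vector $x$ of dominant weight $\lambda$ has $\lambda=\lambda_0$.

Choose a translation $T$ in the affine Weyl group that acts on level zero weights by $T\mu=\mu+\psi(\mu)\delta$, where $\psi(\alpha_b)>0$ for $1\le b\le n$. Take a reduced word $T^k=s_{j_m}\cdots s_{j_1}$. All inversions of $T^k$ have negative classical part. So for every dominant $\mu$ and every $l$,
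$$\langle h_{j_l},s_{j_{l-1}}\cdots s_{j_1}\mu\rangle\le0.$$
Let $P$ be the product of powers of the $\tilde e_{j_l}$ that realizes this word on the weight $\lambda_0+\lambda$.

When $P$ is applied to $v\otimes x$, each step takes both factors from the bottom to the top of their $j_l$-strings. Hence $P(v\otimes x)$ has degree $k\psi(\lambda)$ in $z$. Put $y=\bar R(z)(v\otimes x)$. Then $Py=\bar R(z)P(v\otimes x)$ has degree at most $k\psi(\lambda)+O(1)$. Moreover, the image of $y$ just before step $l$ is killed by $\tilde f_{j_l}$.

On the other hand $y=v\otimes x$ at $z=1$. So $y$ has a nonzero component in $z^pv\otimes\bar V$ for some $p$. Declare different powers of $z$ orthogonal, and use at step $l$ the product basis adapted to $j_l$. That step sends the $j_l$-lowest basis vectors of the relevant weight injectively to the tops of their strings. By the tensor product rule, it takes the first factor to the top of its own string. So the component whose first factor is the successive reflection of $z^pv$ never decreases in norm.

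Therefore $Py$ has a nonzero component of degree $p+k\psi(\lambda_0)$. Letting $k\to\infty$ gives $\psi(\lambda_0)\le\psi(\lambda)$. Since $\lambda\le\lambda_0$, the claim follows.

Now let $\bar V_0$ be the span of the vectors obtained from $v$ by Kashiwara operators. Its orthogonal complement is stable under these operators. If the complement were nonzero, any of its vectors whose weight has maximal length would be extremal. After reflections we could take that weight dominant, and it would equal $\lambda_0$. This is impossible, since $v$ spans that weight space. Hence $\bar V_0=\bar V$.

**Step 4: integrality.** The nonzero $q$-binomial coefficients are units of $\mathcal Z$, so $U_{\mathcal Z}v$ is stable under the Kashiwara operators. By (F3), the vectors of $\bar V$ obtained from $v$ by these operators have integer inner products. Their norms are at most $1$. So the nonzero ones are unit vectors, and any two are orthogonal or equal up to sign.

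By Step 3 they span $\bar V$. With their negatives they form a crystal pseudobase, whose lattice is the part of $\mathcal L$ defined over $\mathbb Q(q_s)$. The equivalence of $\tilde f_jb=b'$ and $\tilde e_jb'=b$ follows from adjointness. The claim in Step 3 gives simplicity. ∎

Simple crystals and their tensor products are connected [AK]. The argument of Step 2 applies to $R_{V,W}$ for any two KR modules, and gives
$$R_{V,W}(z)(b\otimes c)\equiv\pm z^{-H(b\otimes c)}\,\tilde c\otimes\tilde b\qquad\text{at }q=0.\tag{2.3}$$
Here $b\otimes c\mapsto\tilde c\otimes\tilde b$ is a crystal isomorphism, the *combinatorial $R$*. The function $H$ is the *local energy*, normalized as in [KLO]. It vanishes on the product $u^{(a)}_i\otimes u^{(r)}_s$ of the top elements. Under $\tilde e_0$ it changes by $+1$ if $\tilde e_0$ acts on the right factor on both sides, and by $-1$ if it acts on the left factor on both sides. It is constant along all other arrows.

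## 3. Randomized box-ball system

### 3.1. Markov process of the carrier

Fix $(r,s)$ and chemical potentials $\beta\in\mathbb R^n$. Evaluate formal exponentials by $e^{\alpha_a}=e^{\beta_a}$, and give $B^{(a)}_i$ the probability measure $\pi^{(a)}_i(b)=e^{\operatorname{wt}b}/Q^{(a)}_i$.

Let $b_1,b_2,\dots$ be independent with law $\pi^{(r)}_s$. The carrier and its energy are defined by
$$c_0=u^{(a)}_i,\qquad R(c_{k-1}\otimes b_k)=b'_k\otimes c_k,\qquad E^{(a)}_i=\sum_{k=1}^LH(c_{k-1}\otimes b_k).$$
Since $R$ is a weight-preserving bijection, $\pi^{(a)}_i$ is stationary for the chain $(c_k)$ [KLO, Prop. 3.2].

**Proposition 3.1.** *The carrier process is irreducible.*

*Proof.* The stationary measure has full support, so every state is recurrent. As $B^{(a)}_i$ is connected, it suffices to find a state reachable from both $c$ and $\tilde f_jc\ne0$.

Let $\epsilon_j,\varphi_j$ be the string lengths. Choose $b\in B^{(r)}_s$ with $\epsilon_j(b)=0<\varphi_j(b)$, and put $p=b^{\otimes k}$. Then $\tilde f_j(c\otimes p)=\tilde f_jc\otimes p$.

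Suppose the carrier $c$ leaves $p$ in the state $c'$, with output $p'$. For large $k$,
$$\varphi_j(p')\ge\langle h_j,\operatorname{wt}p'\rangle=k\varphi_j(b)+O(1)>\epsilon_j(c').$$
Thus $\tilde f_j(p'\otimes c')=\tilde f_jp'\otimes c'$. So the same input takes $\tilde f_jc$ to $c'$. ∎

### 3.2. Stationary local energy

Define
$$h^{(a)}_i=h^{(a)}_i(\beta)=\sum_{c,b}H(c\otimes b)\,\pi^{(a)}_i(c)\,\pi^{(r)}_s(b).$$
Put $\overline Q^{(a)}_i=e^{-i\varpi_a}Q^{(a)}_i$ and $\nu_a=-\partial_{\beta_a}\log\overline Q^{(r)}_s$. The mean weight of a site is $\sum_a(s\delta_{ar}-(C\nu)_a)\varpi_a$. Weyl symmetry gives
$$(C\nu)_a=s\delta_{ar}\ \text{ if }\beta_a=0,\qquad(C\nu)_a<s\delta_{ar}\ \text{ if }\beta_a>0.\tag{3.1}$$

Let $\beta^+$ be the orthogonal projection of $\beta$ onto the dominant chamber. As $G$ is positive definite, it is characterized by
$$\beta^+=\beta+C^{\mathsf T}\omega,\qquad\beta^+\ge0,\quad\omega\ge0,\quad\omega\cdot\beta^+=0.\tag{3.2}$$
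In particular $\beta^+=\beta$ when $\beta\ge0$.

**Theorem 3.2.** *For every $\beta\in\mathbb R^n$ and $\epsilon>0$, the probability that $|E^{(a)}_i/L-h^{(a)}_i(\beta)|>\epsilon$ is exponentially small in $L$. If the state is conditioned to be $\mathfrak g$-highest, the same holds with $h^{(a)}_i(\beta^+)$.*

*Proof.* The first statement is the usual concentration bound for an additive functional of the finite irreducible chain $(c_{k-1},b_k)$.

If $\beta\ge0$, every simple $\mathfrak g$-module satisfies $\operatorname{ch}V(\lambda)\le e^\lambda\dim V(\lambda)$. So the state is highest with probability at least $L^{-O(1)}$, and exponential bounds survive the conditioning.

In general, the highest ensemble at $\beta$ is the one at $\beta^+$ reweighted by $e^{-\omega\cdot p}\le1$, where $\sum p_a\varpi_a$ is the total weight. By (3.1), (3.2) and Cramér's bound, $\omega\cdot p/L\to0$ in probability in the highest ensemble at $\beta^+$. So the normalizing constant is $e^{-o(L)}$, and exponential bounds survive again. ∎

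### 3.3. Energy as a pole count

For a nonzero rational function $f(z)$, let $\mathcal N(f)$ be the number of poles minus the number of zeros in the disc $\operatorname{val}z>0$. Put $W=W^{(r)}_s$.

Let $M$ be a tensor product of modules of the form $(W^{(b)}_j)_c$. Identify $W\otimes M$ with $M\otimes W$ by the flip, and let $D_\mu(M)$ be the determinant of $R_{M,W}(z)$ on the weight space $\mu$. Define
$$h(M)=\frac{\sum_\mu\mathcal N(D_\mu(M))\,e^\mu}{\operatorname{ch}M\,\operatorname{ch}W}.$$
Relations between energies and the denominators of weight blocks of $R$ matrices also appear in [QC].

**Lemma 3.3.** *We have $h(M\otimes M')=h(M)+h(M')$. If $|\operatorname{val}c|\le1/t_a$, then $h((W^{(a)}_i)_c)=h^{(a)}_i$. Moreover $h^{(a)}_i$ is bounded in $i$.*

*Proof.* Additivity follows by taking determinants in
$$R_{M\otimes M',W}=(R_{M,W}\otimes1)(1\otimes R_{M',W}).$$

By (2.3), $D_\mu(W^{(a)}_i)$ reduces at $q=0$ to $\pm z^{-\sum H}$, where the sum runs over the elements of weight $\mu$. Factoring it into linear terms shows that $\mathcal N(D_\mu)=\sum H$. This is the case $c=1$.

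By Lemma 2.1 and (F1), the poles of $D_\mu$ have valuation at least $\kappa>1/t_a$, and its zeros have valuation at most $-\kappa$. So replacing $z$ by $z/c$ does not change $\mathcal N$.

Finally, $\mathcal N(D_\mu)$ lies between $0$ and the dimension of the weight space times the degree of the denominator. Lemma 2.1(ii) gives boundedness. ∎

## 4. Fermionic form

### 4.1. The ensemble of Young diagrams

Put $g^{(a)}_i=\delta_{ar}\min(i,s)$. For a summable array $\rho\ge0$, put
$$\varepsilon[\rho]^{(a)}_i=\sum_j\min(i,j)\rho^{(a)}_j,\qquad\sigma[\rho]=g-\mathsf C\varepsilon[\rho].$$
Then $\Delta\varepsilon[\rho]=\rho$, and
$$d_a(\mathsf C\varepsilon[\rho])^{(a)}_i=\sum_{b,j}K_{ai,bj}\,\rho^{(b)}_j,\qquad K_{ai,bj}=G_{ab}\,t_at_b\min(i/t_a,j/t_b).\tag{4.1}$$
The kernel $K$ is symmetric and positive semidefinite, being an entrywise product of such kernels.

Given Young diagrams $\mu_1,\dots,\mu_n$, let $m^{(a)}_i$ count the rows of length $i$ in $\mu_a$. Put $e=\varepsilon[m]$ and $p=Lg-\mathsf Ce$. We call $m$ a *configuration* if $p\ge0$. The Fermionic form of [HKOTY, HKOTT] gives the following measure on configurations:
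$$\operatorname{Prob}(m)\propto e^{-\sum_a\beta_a|\mu_a|}\prod_{a,i}\binom{p^{(a)}_i+m^{(a)}_i}{m^{(a)}_i}.\tag{4.2}$$

The scaled array $m/L$ lies in $\mathcal K=\{\rho\ge0:\sigma[\rho]\ge0\}$. Taking $i=Nt_a$ in these inequalities, applying $C^{-1}$ and letting $N\to\infty$, we get
$$\varepsilon[\rho]^{(a)}_\infty=\sum_jj\rho^{(a)}_j\le s(C^{-1})_{ar}\qquad(\rho\in\mathcal K).\tag{4.3}$$
Thus $\mathcal K$ is compact in the product topology, and $\varepsilon[\rho]^{(a)}_i$ is continuous on it for finite $i$.

### 4.2. The $Q$-system

Taking characters in (2.1) gives $(Q^{(a)}_i)^2=Q^{(a)}_{i-1}Q^{(a)}_{i+1}+\operatorname{ch}S^{(a)}_i$. Put
$$Y^{(a)}_i=\frac{Q^{(a)}_{i-1}Q^{(a)}_{i+1}}{\operatorname{ch}S^{(a)}_i},\qquad\ell^{(a)}_i=\frac1{d_a}\log\overline Q^{(a)}_i,\qquad\eta=\Delta\ell.$$
By (2.2),
$$\log(1+Y^{(a)}_i)=i\beta_a+d_a(\mathsf C\ell)^{(a)}_i,\qquad\log(1+1/Y^{(a)}_i)=d_a\eta^{(a)}_i.\tag{4.4}$$

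Suppose $\beta\ge0$. Then $1\le\overline Q^{(a)}_i\le\dim W^{(a)}_i$. By (F6), the increments of the concave sequence $\ell^{(a)}_i$ decrease to $0$. Hence $\ell=\varepsilon[\eta]$, and the arrays $\eta$ and $1/Y$ are summable.

## 5. TBA analysis

### 5.1. The difference equation and the limit shape

The TBA difference equation is
$$\delta_{ar}\min(i,s)-\sum_bC_{ab}\,\varepsilon^{(b)}(it_b/t_a)=Y^{(a)}_i\bigl(2\varepsilon^{(a)}_i-\varepsilon^{(a)}_{i-1}-\varepsilon^{(a)}_{i+1}\bigr),\qquad\varepsilon^{(a)}_0=0.\tag{5.1}$$
In simply-laced untwisted types it is the equation of [KLO].

**Theorem 5.1.** *In every affine type and for every $\beta$, the array $\varepsilon^{(a)}_i=h^{(a)}_i/d_a$ solves (5.1). If $\beta\ge0$, it is the only bounded solution, it is strictly concave in $i$, and $\varepsilon^{(a)}_\infty=\nu_a$.*

Put $\Phi(u,v)=(u+v)\log(u+v)-u\log u-v\log v$, and define the entropy
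$$\mathcal S(\rho)=\sum_{a,i}\Phi\bigl(\rho^{(a)}_i,\sigma[\rho]^{(a)}_i\bigr).$$
To allow for boxes escaping into very long rows, we use the compact convex set
$$\hat{\mathcal K}=\{(\rho,w)\in\mathcal K\times\mathbb R^n:\ w\ge\varepsilon[\rho]_\infty,\ Cw\le g_\infty\},\qquad g_\infty=(s\delta_{ar})_a.$$

**Theorem 5.2.** *Let $\beta\in\mathbb R^n$. Under (4.2), the pair $(m/L,(|\mu_a|/L)_a)$ satisfies a large deviation principle on $\hat{\mathcal K}$ with speed $L$ and rate function*
$$I(\rho,w)=\beta\cdot w-\mathcal S(\rho)+s\omega_r+\log\overline Q^{(r)}_s(\beta^+).$$
*This function has a unique zero. For every $\epsilon>0$, the probability that*
$$\sup_{a,i}\bigl|e^{(a)}_i/L-h^{(a)}_i(\beta^+)/d_a\bigr|>\epsilon$$
*is exponentially small in $L$.*

### 5.2. Proof of Theorem 5.1

Let $M$, $M'$ and $S$ be the three modules in (2.1), in that order. Put $\gamma=a_{S,W}/a_{M,W}$. In untwisted types this ratio can be read from [FM]. We compute it directly in all types.

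**Lemma 5.3.** *The series $\gamma$ is rational, and $\mathcal N(\gamma)=d_a\delta_{ar}\min(i,s)$.*

*Proof.* Let $\gamma_{ar}$ be $\gamma$ in the case $i=s=1$. By (F1) and (F5),
$$\gamma(z)=\prod_{k=1}^i\prod_{l=1}^s\gamma_{ar}\bigl(z\,\theta_r^{s+1-2l}\theta_a^{2k-i-1}\bigr).\tag{5.2}$$

Write $V=V_a$, $f=f_a$ and $d=d_a$. The weight space $2\varpi_a-\alpha_a$ of $V_x\otimes V_y$ has a basis consisting of $f(v\otimes v)$ and a $\mathfrak g$-highest vector $\xi$. Both are independent of $x,y$, and both involve $fv\otimes v$ and $v\otimes fv$ with nonzero coefficients.

By (F2), $V_\theta\otimes V_{1/\theta}$ maps onto $W^{(a)}_2$. The kernel has class $[S^{(a)}_1]$ and top vector $\xi$. So, if $v_r$ is the top vector of $V_r$,
$$\bigl(R_{V,V_r}(z/\theta)\otimes1\bigr)\bigl(1\otimes R_{V,V_r}(z\theta)\bigr)(\xi\otimes v_r)=\gamma_{ar}(z)\,v_r\otimes\xi.\tag{5.3}$$
If $r\ne a$, then $fv\otimes v_r=f(v\otimes v_r)$. The left side of (5.3) is then independent of $z$, so $\gamma_{ar}$ is constant.

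Let $r=a$. The map $R_{V,V}(z)$ fixes $f(v\otimes v)$ and multiplies $\xi$ by a scalar $\tau(z)$. Let $X\in U^+$ be the root vector of weight $d\delta-\alpha_a$. Up to a Cartan factor it is a Drinfeld lowering generator, so $Xv$ is a nonzero multiple of $fv$.

Let $P(x,y)$ be the coefficient of $\xi$ in $X(v\otimes v)\in V_x\otimes V_y$. It is a homogeneous polynomial of degree $d$. Its $x^d$ term comes from $Xv\otimes v$ and is nonzero.

If $y^d=\theta^{2d}x^d$, the top vector generates a twist of $W^{(a)}_2$. By (F4) this submodule does not contain $\xi$. So $P$ is proportional to $y^d-\theta^{2d}x^d$. The intertwining relation $\tau(y/x)P(x,y)=P(y,x)$ now gives
$$\tau(z)=\frac{1-\theta^{2d}z^d}{z^d-\theta^{2d}}.$$

The coefficient of $v\otimes fv$ in $R_{V,V}(z)(fv\otimes v)$ is a nonzero constant times $1-\tau(z)$. Comparing coefficients of $v\otimes v\otimes fv$ in (5.3), we get
$$\gamma_{aa}(z)=\text{const}\cdot\bigl(1-\tau(z\theta)\bigr)=\text{const}\cdot\frac{1-\theta^dz^d}{z^d-\theta^d}.$$

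Thus $\mathcal N(\gamma_{aa}(z\theta^j))$ equals $d$ for $j\in\{-1,0\}$ and vanishes for all other integers $j$. The factors of (5.2) that contribute are those with $k-l=\lfloor(i-s)/2\rfloor$. There are $\min(i,s)$ of them. ∎

**Proposition 5.4.** *The array $\varepsilon^{(a)}_i=h^{(a)}_i/d_a$ solves (5.1).*

*Proof.* By functoriality, the determinant of the universal $R$ matrix on a weight space is multiplicative along composition series. Since $a_{M,W}=a_{M',W}$, equation (2.1) gives
$$D_\mu(M)=D_\mu(M')\,D_\mu(S)\,\gamma^{\dim(S\otimes W)_\mu}.$$
Apply $\mathcal N$, multiply by $e^\mu$, sum over $\mu$, and divide by $\operatorname{ch}S\,\operatorname{ch}W$. The result is
$$(1+Y^{(a)}_i)\,h(M)=Y^{(a)}_i\,h(M')+h(S)+\mathcal N(\gamma).$$
By Lemma 3.3 and (2.2),
$$h(M)=2d_a\varepsilon^{(a)}_i,\qquad h(M')=d_a(\varepsilon^{(a)}_{i-1}+\varepsilon^{(a)}_{i+1}),\qquad h(S)=d_a(2\varepsilon-\mathsf C\varepsilon)^{(a)}_i.$$
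Substituting these and Lemma 5.3 gives (5.1). ∎

In the rest of this subsection $\beta\ge0$.

**Proposition 5.5.** *Equation (5.1) has exactly one bounded solution. It equals $\varepsilon[\rho^*]$ for an array $\rho^*\in\mathcal K$ with positive entries.*

*Proof.* *Uniqueness.* Let $f$ be the difference of two bounded solutions, so that $Y\Delta f=-\mathsf Cf$. Since $1/Y$ is summable, so is $\Delta f$. The increments of $f$ therefore converge, and the limit is $0$ because $f$ is bounded.

Put $\phi_a(u)=f^{(a)}(t_au)$. Summation by parts gives, as $N\to\infty$,
$$\sum_a\sum_{i\le Nt_a}d_a(\Delta f)^{(a)}_i(\mathsf Cf)^{(a)}_i=\int_0^N\sum_{a,b}G_{ab}\,\phi_a'\phi_b'\,du+o(1).$$
The left side equals $-\sum d_aY(\Delta f)^2\le0$. As $G$ is positive definite, $f=0$.

*Existence.* Minimize the strictly convex function
$$\tfrac12\langle\rho,K\rho\rangle+\sum_{a,i}d_a\bigl(\tfrac12Y\rho^2-g\rho\bigr)^{(a)}_i$$
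over arrays $\rho\ge0$ supported on $i\le Nt_a$. Write $\sigma=\sigma[\rho]$ for the minimizer. On this range $Y\rho\ge\sigma$, with equality wherever $\rho>0$.

The sequence $i\mapsto\sigma^{(a)}_i$ is bounded, vanishes at $0$, and is positive on the support of $\rho^{(a)}$. It is concave at every other index, because $C_{ab}\le0$ for $b\ne a$. So it is nonnegative everywhere. Hence $\rho\in\mathcal K$, and $\sigma=Y\rho$ for $i\le Nt_a$. A limit point $\rho^*$ as $N\to\infty$ satisfies $\sigma[\rho^*]=Y\rho^*$, which is (5.1).

*Positivity.* Suppose an entry of $\rho^{*(a)}$ vanishes. Then $\sigma[\rho^*]^{(a)}$ vanishes there, and by concavity also at the adjacent indices. Repeating this, $\rho^{*(a)}$ and $\sigma[\rho^*]^{(a)}$ vanish identically. This forces $a\ne r$, and $\rho^{*(b)}=0$ for all neighbours $b$ of $a$. That is impossible on a connected Dynkin diagram. ∎

**Proposition 5.6.** *For $\rho\in\mathcal K$,*
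$$F_\beta(\rho):=\beta\cdot\varepsilon[\rho]_\infty-\mathcal S(\rho)+\log\overline Q^{(r)}_s(\beta)\ge0,$$
*with equality exactly at $\rho^*$. Moreover $\varepsilon[\rho^*]_\infty=\nu$.*

*Proof.* Write $\sigma=\sigma[\rho]$. By (4.1), (4.4) and $\ell=\varepsilon[\eta]$,
$$\sum_{a,i}\bigl(\rho\log(1+Y)+\sigma\log(1+1/Y)\bigr)^{(a)}_i=\beta\cdot\varepsilon[\rho]_\infty+\langle\rho,K\eta\rangle+d_r\ell^{(r)}_s-\langle\eta,K\rho\rangle.$$
The double sums converge absolutely by (4.3), and they cancel. Gibbs' inequality states that
$$\Phi(u,v)\le u\log(1+Y)+v\log(1+1/Y),$$
with equality if and only if $v=Yu$. Together with Proposition 5.5 this proves the first assertion.

The function $\beta'\mapsto F_{\beta'}(\rho^*(\beta))$ on the orthant $\beta'\ge0$ is thus minimal at $\beta$. Its gradient there is $u=\varepsilon[\rho^*]_\infty-\nu$. So
$$u\ge0,\qquad\beta\cdot u=0,\qquad C(\nu+u)\le g_\infty,\tag{5.4}$$
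where the last inequality expresses $\sigma[\rho^*]\ge0$ at $i=\infty$.

By (3.1), the conditions (5.4) imply $u_a(Cu)_a\le0$ for every $a$. Hence $\sum G_{ab}u_au_b\le0$, and $u=0$. ∎

The array $h^{(a)}_i/d_a$ is bounded by Lemma 3.3. By Propositions 5.4 and 5.5 it equals $\varepsilon[\rho^*]$, and Proposition 5.6 gives its boundary value. This proves Theorem 5.1. ∎

### 5.3. Proof of Theorem 5.2

*Continuity of the entropy.* The array $\sigma[\rho]$ is uniformly bounded on $\mathcal K$, so each term of $\mathcal S$ is $O\bigl((\rho^{(a)}_i)^{3/4}\bigr)$. Hölder's inequality gives
$$\sum_{i>N}(\rho^{(a)}_i)^{3/4}\le\Bigl(\sum_ii\rho^{(a)}_i\Bigr)^{3/4}\Bigl(\sum_{i>N}i^{-3}\Bigr)^{1/4}.$$
By (4.3) the tails are uniformly small. Hence $I$ is continuous on $\hat{\mathcal K}$.

*Weights of configurations.* Each $\mu_a$ has $O(L)$ boxes. So there are $e^{O(\sqrt L)}$ configurations, and each has $O(\sqrt L)$ nonzero entries. We have
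$$\frac{e^{\Phi(m,p)}}{m+p+1}\le\binom{m+p}{m}\le e^{\Phi(m,p)}.$$
Therefore the weight (4.2) of a configuration with scaled point $(\rho,w)$ is, uniformly,
$$\exp\bigl(-L(\beta\cdot w-\mathcal S(\rho))+O(\sqrt L\log L)\bigr).\tag{5.5}$$

*Approximation.* We show that every neighbourhood of a point $(\rho,w)\in\hat{\mathcal K}$ contains a scaled configuration for all large $L$.

First mix $(\rho,w)$ with a small multiple of $(\rho^*,\nu)$, taken at any strictly positive chemical potential. By Propositions 5.5, 5.6 and (3.1), we may then assume that $\sigma[\rho]$ and $g_\infty-Cw$ are bounded below by a positive constant.

Next delete the entries of $\rho$ with $i>Nt_a$, for a large $N\ge s$. This changes $\sigma[\rho]$ uniformly little. Put $u=w-\varepsilon[\rho]_\infty$ for the truncated array, and add the entry $u_a/(N't_a)$ at $(a,N't_a)$, with $N'\gg N$. The resulting array $\rho'$ satisfies $\varepsilon[\rho']_\infty=w$ and
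$$\sigma[\rho']^{(a)}_i=\sigma[\rho]^{(a)}_i-\min\bigl(1,\,i/(N't_a)\bigr)(Cu)_a.$$
For $i\le Nt_a$ the correction is small. For larger $i$ the right side is a convex combination of $\sigma[\rho]^{(a)}_\infty$ and $(g_\infty-Cw)_a$. So $\sigma[\rho']$ is bounded below by a positive constant. Since $\rho'$ has finite support, $\lfloor L\rho'\rfloor$ is a configuration for large $L$, as required.

These three facts give the large deviation principle, with rate function $\beta\cdot w-\mathcal S(\rho)$ minus its minimum.

*The minimum.* By (3.2),
$$I(\rho,w)=F_{\beta^+}(\rho)+\beta^+\cdot(w-\varepsilon[\rho]_\infty)+\omega\cdot(g_\infty-Cw).$$
The three terms are nonnegative. They vanish at $(\rho^*,\nu)$, taken at $\beta^+$, by Proposition 5.6 and (3.1). Conversely, at any zero we have $\rho=\rho^*$, and $u=w-\nu$ satisfies (5.4) for $\beta^+$. So $w=\nu$.

Thus $e^{(a)}_i/L$ concentrates exponentially at $h^{(a)}_i(\beta^+)/d_a$ for each finite $i$ and for $i=\infty$. Monotonicity in $i$ makes this uniform. ∎

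## 6. Examples

Take $\beta=0$ and $(r,s)=(1,1)$.

**Type $A^{(2)}_2$.** Here $C=(1)$, $Q_i=(i+1)(i+2)/2$ and $Y_i=i(i+3)/2$. The bounded solution of (5.1) is
$$h_i=1-\frac{2(2i+3)}{3(i+1)(i+2)}.$$
The square of the three-element crystal has components of sizes $5,3,1$, with energies $0,1,1$. This agrees with $h_1=4/9$.

**Type $C^{(1)}_2$, with $\alpha_1$ short.** Here $Q^{(1)}_1=4$, $Q^{(1)}_2=11$ and $Q^{(2)}_1=5$. Counting energies gives $h^{(1)}_1=6/16$, $h^{(1)}_2=24/44$ and $h^{(2)}_1=4/20$. Equation (5.1) at $(a,i)=(1,1)$ reads
$$1-\tfrac34+\tfrac15=\tfrac{11}5\bigl(\tfrac34-\tfrac6{11}\bigr),$$
and both sides equal $9/20$.

## 7. Discussion

Theorems 3.2, 5.1 and 5.2 show that carrier energies and the Fermionic measure give the same limit shape in every affine type. No bijection between states and rigged configurations is used. Accordingly, the state-by-state soliton/string correspondence and the $X=M$ conjecture are not proved here.

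Theorem 2.2 produces pseudobases, as do the earlier existence results in exceptional types. This suffices for the crystals and for the BBS. We do not address the removal of the signs or the perfectness of these crystals.
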